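\documentclass[a4paper,12pt]{article}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\finpreuve}{\hspace{\stretch{1}}$\square$\medskip}
\newcommand{\prg}[1]{\medskip\noindent{\bf #1.} }
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Sharp phase transition for the vacant set\\ of the Boolean model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the complement of the Poisson Boolean model in $\R^d$, $d\ge2$.
Our only assumption is that the radii have a finite $d^{\rm th}$ moment, without which this set is empty.
We prove that its phase transition is sharp on both sides.
Above the critical intensity, connection probabilities decay exponentially.
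Below it, the vacant set percolates in a thick two-dimensional slab.
\end{abstract}

\section{Introduction and statement of the main result}

\subsection{The Boolean model and its vacant set}

Fix $d\ge2$ and a non-zero finite measure $\mu$ on $]0,+\infty[$.
Consider a Poisson collection of open balls $B(c,r)$ with intensity $dc\,\mu(dr)$.
Their union is the Boolean model driven by $\mu$, and its complement $V(\mu)$ is the vacant set (see \cite{MR}).
By a result of Hall \cite{Hall}, $V(\mu)$ is almost surely empty unless
\begin{equation}\label{e:moment}
\int r^d\,\mu(dr)<\infty.
\end{equation}
We assume \eqref{e:moment} throughout. A bounded set then meets finitely many balls.

\subsection{Percolation in the vacant set}

We write $A\lr B$ when a vacant path joins $A$ to $B$.
Let $S(r)$ be the sphere of radius $r$ around the origin, and let
$$p(r,\mu)=P\big(S(r/2)\lr S(r)\hbox{ in }V(\mu)\big).$$
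A slab is a set of the form $\R^2\times[-h,h]^{d-2}$.
We say that a random set percolates if it almost surely has an unbounded component.
There are three natural thresholds:
\begin{align*}
\lambda^*_{\rm slab}(\mu)&=\sup\{\lambda:\hbox{the intersection of $V(\lambda\mu)$ with some slab percolates}\},\\
\lambda^*_c(\mu)&=\sup\{\lambda: V(\lambda\mu)\hbox{ percolates}\},\\
\widehat\lambda^*_c(\mu)&=\inf\{\lambda: p(r,\lambda\mu)\to0\hbox{ as }r\to\infty\}.
\end{align*}
The last one is the vacant counterpart of the threshold used by Gou\'er\'e \cite{G-multi} to study the multiscale Boolean model.
Clearly $\lambda^*_{\rm slab}\le\lambda^*_c\le\widehat\lambda^*_c$.
Renormalization arguments need $\lambda<\lambda^*_{\rm slab}$ or $\lambda>\widehat\lambda^*_c$, so one wants to know whether there is an intermediate phase.

Penrose \cite{Penrose} and Ahlberg, Tassion and Teixeira \cite{ATT2} showed that $\lambda_c^*$ is positive under \eqref{e:moment}.
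In the plane, duality and Russo--Seymour--Welsh theory settle the question.

\begin{theorem}[\cite{ATT1,ATT2,Penrose}]
If $d=2$, the three thresholds coincide.
\end{theorem}

In higher dimensions, Duminil-Copin, Raoufi and Tassion treated one side of the transition for bounded radii.

\begin{theorem}[\cite{DRT}]
If $\mu$ has bounded support and $\lambda>\lambda_c^*(\mu)$, then the probability of $\{0\lr S(r)\}$ in $V(\lambda\mu)$ decays exponentially in $r$.
\end{theorem}

For the occupied set, the same paper proves subcritical sharpness under a moment of order $5d-3$.
Dembin and Tassion \cite{DT} prove it for all but countably many power laws, and obtain percolation in slabs under \eqref{e:moment}.
In their subcritical argument, large balls serve as seeds for the renormalization of Grimmett and Marstrand \cite{GM}.
In the vacant set, large balls are obstacles, and large seeds are exponentially rare.

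\subsection{The main result}

\begin{theorem}\label{th:main}
Let $d\ge2$ and assume \eqref{e:moment}.
\begin{enumerate}
\item If $\lambda>\lambda_c^*(\mu)$, there exists $c>0$ such that, for all large $r$,
$$P\big(S(1)\lr S(r)\hbox{ in }V(\lambda\mu)\big)\le e^{-cr}.$$
\item If $\lambda<\lambda_c^*(\mu)$, the intersection of $V(\lambda\mu)$ with a thick enough slab percolates.
\end{enumerate}
In particular $\lambda^*_{\rm slab}(\mu)=\lambda^*_c(\mu)=\widehat\lambda^*_c(\mu)$.
\end{theorem}

\begin{corollary}\label{c:trunc}
If $\mu^{\le r}$ denotes the restriction of $\mu$ to $]0,r]$, then $\lambda_c^*(\mu^{\le r})\to\lambda_c^*(\mu)$ as $r\to\infty$.
\end{corollary}

The main tool is a gluing inequality, Proposition \ref{p:key}, proved in Section \ref{s:gluing}.
Theorem \ref{th:main} and Corollary \ref{c:trunc} are deduced from it in Section \ref{s:proof}.

\prg{Remarks}
\begin{itemize}
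\item For $d\ge3$, we know of no published proof of the first item for unbounded radii, nor of the second item even for constant radii.
The proof below uses neither of the two earlier theorems.
\item We do not decide whether $V(\lambda_c^*\mu)$ percolates when $d\ge3$.
The inequality conjectured by Kozma and Nitzan \cite{KN}, now proved (see \cite{G-KN}), answers this question for Bernoulli percolation.
It does not apply here, since one ball can block several separate passages.
\end{itemize}

\section{A gluing inequality}\label{s:gluing}

\subsection{Some notations}

We write $\Lambda_a(z)=z+[-a,a]^d$ and $\Lambda_a=\Lambda_a(0)$.
The parameter $\delta$ always lies in $]0,1/10]$.
Let $\nu$ be a finite measure satisfying \eqref{e:moment}.
Given $M<\infty$, let $\mathcal M$ be the set of such measures with $\int(1+r)^d\nu(dr)\le M$.
Let $\xi$ be a Poisson process on $\R^d\times]0,+\infty[\times[0,1]$ with intensity $dc\,\nu(dr)\,d\zeta$.

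\prg{Frames}
A \emph{frame} consists of a Borel set $Z$, a compact set $F$, and one or two compact sets $X,Y$.
The compact sets are always semi-algebraic, so that connection events are measurable.
A box is \emph{free} if it is contained in $F\cap Z$ and meets neither $X$ nor $Y$.

\prg{Sprinkling}
A \emph{sprinkling} is a Borel function $u:\R^d\to[0,+\infty[$. It thins and shrinks the balls:
$$
V_u=F\setminus\bigcup\big\{B(c,e^{-u(c)}r):\ (c,r,\zeta)\in\xi,\ c\in Z,\ \zeta\le e^{-du(c)}\big\}.
$$
This set increases with $u$. We write $P_u$ for probabilities of events about $V_u$.
An event is increasing if it is preserved when the vacant set grows. Increasing events satisfy the FKG inequality.

A constant sprinkling $a$ replaces $\nu$ by the image $\nu_a$ of $e^{-da}\nu$ under $r\mapsto e^{-a}r$.
One has $(\nu_a)_{a'}=\nu_{a+a'}$, and
\begin{equation}\label{e:scaling}
e^{a}V(\nu_a)\hbox{ has the law of }V(e^{-2da}\nu).
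\end{equation}
The class $\mathcal M$ is stable under $\nu\mapsto\nu_a$ and under restriction.

\prg{Freezing}
To \emph{freeze} some of the balls is to condition on them and remove them from $F$.
This gives a random frame, independent of the other balls.
If the radii are at most $s$ and we freeze the balls centered outside $\Lambda_a$, then free boxes contained in $\Lambda_{a-s}$ remain free.
Finally, if $X$ does not meet a box $\Lambda$, the event $\{X\lr\Lambda\}$ does not depend on the balls contained in the interior of $\Lambda$. To see this, stop the path when it first hits $\Lambda$.

\begin{prop}\label{p:key}
Given $\delta$ and $M$, there exist $R\ge1$ and $\kappa\in]0,1[$ with the following property.
Let $t\ge1$, let $\nu\in\mathcal M$ be carried by $]0,t]$, and consider a frame in which $\Lambda_{Rt}$ is free. Then
$$
P_{3\delta}(X\lr Y)\ \ge\ (1-\kappa)\,P_0(X\lr Y)+\kappa\,P(X\lr Y\hbox{ in }V_0\cup\Lambda_t).
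$$
\end{prop}

\subsection{Ideas}

Proposition \ref{p:key} says that sprinkling around a box is as good as emptying it with probability $\kappa$, where $\kappa$ does not depend on the size of the box.
This supplies the missing seeds.

The main step, Proposition \ref{p:focus}, concerns one cluster.
If it reaches $\Lambda_t$, then after sprinkling it reaches a prescribed smaller box $\Lambda_{t'}$ at a cost of only $(t'/t)^\epsilon$.
Two facts are combined. First, sprinkling pays for a slight deformation of space, so the target can be moved.
If hitting a box is almost decided far away from it, this shows that a box twenty times smaller is hit with almost the same probability.
Second, if it is not almost decided, the OSSS inequality shows that either sprinkling has a large effect, which cannot last, or the cluster hits a tiny box with a fair probability.

This has to be repeated about $\ln t$ times, and the sprinklings must not add up.
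We therefore sprinkle only a sparse random set of tiles near the target, and end each round at an untouched place.
The loss $(t'/t)^\epsilon$ is then removed by trying to glue the two clusters in many places.

Several ingredients have a history.
The OSSS inequality \cite{OSSS} was applied to this model in \cite{DRT}.
Trading intensity against radii is classical \cite{MR,G-multi}, and slow deformations of point configurations appear in Mermin--Wagner arguments \cite{Ri}.
Lemma \ref{l:thin} is a Poisson relative of Theorem 2.38 in \cite{Grimmett}.
Exchanging one local modification for another, one site at a time, is in the spirit of \cite{AG,DGRS}.

\subsection{Two effects of sprinkling}

\begin{lemma}\label{l:thin}
Let $A$ be an increasing event and $q=P_u(A)$. Then
$$P_{u+\delta}(A)\ge q^{1-\delta}\ge q+\delta q(1-q).$$
\end{lemma}

\prg{Proof}
Let $k=\lfloor1/\delta\rfloor$ and color the balls uniformly and independently with $k$ colors.
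Let $A_i$ be the event that $A$ occurs once color $i$ is erased. Then $A\subset\bigcap_iA_i$.
The color classes are independent, and $A_i$ does not depend on the $i^{\rm th}$ one.
The Loomis--Whitney inequality for product measures \cite{Finner} gives $q\le\prod_iP(A_i)^{1/(k-1)}$.
Thus $P(A_1)\ge q^{1-1/k}\ge q^{1-\delta}$.
Since $1-1/k\ge e^{-d\delta}$, we have $P_{u+\delta}(A)\ge P(A_1)$.
The second inequality follows from $q^{-\delta}\ge1+\delta\ln(1/q)$. \finpreuve

\begin{lemma}\label{l:shift}
Assume that $\Lambda_{3\rho}(y)$ is free and that the radii are at most $\rho$.
Let $D\subset U\subset\Lambda_\rho(y)$ be boxes and let $v\in\R^d$ satisfy $|v|\le\delta\rho/2$.
Let $u$ be a sprinkling bounded by $a$ on $Z$.
Set $u'(c)=u(c-v)$ on $U+v$ and $u'=a+\delta$ elsewhere. Then
$$P_{u'}(X\lr D+v)\ge P_u(X\lr D).$$
\end{lemma}

\prg{Proof}
Let $\chi$ be a $1/\rho$-Lipschitz function equal to $1$ on $\Lambda_{2\rho}(y)$ and to $0$ outside $\Lambda_{3\rho}(y)$.
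Set $\varphi(x)=x+\chi(x)v$.
This is a homeomorphism of $\R^d$ which preserves $Z$ and $F$ and fixes $X$.
Its Jacobian is at most $1+\delta\le e^{d\delta}$, and $|\varphi(x)-\varphi(x')|\ge e^{-\delta}|x-x'|$.
Hence $B(\varphi(c),e^{-\delta}r)\subset\varphi(B(c,r))$ for all $c$ and $r$.

Move the centers of the balls of $V_u$ by $\varphi$.
If $c\in U$, then $\varphi$ acts on the ball as a translation and $u'(\varphi(c))=u(c)$.
If $c\in Z\setminus U$, then $u'(\varphi(c))\ge u(c)+\delta$.
In both cases the moved centers have intensity at least $e^{-du'}$.
We can therefore obtain the centers for $u'$ by thinning them.
Each ball for $u'$ is then contained in the image of a ball for $u$.
In this coupling $\varphi(V_u)\subset V_{u'}$, and $\varphi(D)=D+v$. \finpreuve

\subsection{Reaching a small box}

Set $b=100\sqrt d/\delta$.

\begin{lemma}\label{l:round}
There exists $C_1=C_1(d)$ such that the following holds.
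Assume that the radii are at most $s$, and let $t\ge3s$.
Consider a random frame, independent of $\xi$, in which $\Lambda_{2bt}$ is free.
Assume $P_0(X\lr\Lambda_t)\ge w>0$.
Then there is a deterministic $x\in\Lambda_{bt}$ such that
$$
P_u\big(X\lr\Lambda_{3s}(x)\big)\ge\left(\frac{\delta w}{\ln(t/s)}\right)^{C_1},
$$
where $u=0$ on $\Lambda_{6s}(x)$ and $u=2\delta$ elsewhere.
\end{lemma}

We use the following form of the OSSS inequality \cite{OSSS,DRT}.
Let $f$ be a $\{0,1\}$-valued function of finitely many independent random variables, determined by an algorithm which reveals them one at a time.
Then ${\rm Var}(f)\le\sum_xr_xI_x$, where $r_x$ is the probability that variable $x$ is revealed, and $I_x$ is the probability that $f$ changes when this variable is resampled.

\prg{Proof of Lemma \ref{l:round}}
By scaling we take $s=1$.
Set $\eta=c_0\delta w/\ln t$, where $c_0=c_0(d)>0$ is small enough for the inequalities below.
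It suffices to get the lower bound $\eta^{2d+3}/4$.

Let $t_j=20^{-j}t$ and $\rho_j=bt_j$.
Let $m$ be the first $j\ge0$ such that $t_j\le\eta^{-2}$. Then $m\le\ln t$.
If $m=0$, cover $\Lambda_t$ by the boxes $\Lambda_3(x)$, $x\in\Z^d\cap\Lambda_t$, and use a union bound.
Assume now $m\ge1$.

The tiles are the cubes $T_x=x+[0,1[^d$, $x\in\Z^d$.
Let $\alpha_0=36^{-d}/2$ and $\alpha\in[0,\alpha_0]$.
Let $(\sigma_x)$ be independent Bernoulli variables with parameter $\alpha$.
Denote by $Q_{y,\rho}$ the law of the model whose sprinkling is $\delta\sigma_x$ on $T_x\cap\Lambda_\rho(y)$ and $2\delta$ outside $\Lambda_\rho(y)$.
Replacing $\Lambda_\rho(y)$ by a smaller box increases the vacant set. Put
$$g_j=Q_{0,\rho_j}(X\lr\Lambda_{t_j}),$$
so that $g_0\ge w$.

\prg{Step 1: dividing the target by twenty}
Fix $j<m$ and an integer $n\in[\rho_j/2,\rho_j]$, and work under $Q_{0,\rho_j}$.
The variable of a tile consists of $\sigma_x$ and of the points of $\xi$ centered in it.
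Let $\mathcal F$ be generated by the frame and by the variables of the tiles not contained in $\Lambda_n$.
Given $\mathcal F$, we have a frame with $Z=\Lambda_n$ in which $\Lambda_{n-1}$ is free and the sprinkling is at most $\delta$.

Cover $\Lambda_{t_j}$ by $N\le81^d$ boxes $D_z=\Lambda_{t_{j+1}}(z)$ with $z\in\Z^d\cap\Lambda_{t_j}$.
Let $\beta_z$ be the conditional probability of $\{X\lr D_z\}$ given $\mathcal F$, and let $\beta=\max_z\beta_z$.
Given $\mathcal F$ and the $\sigma_x$, apply Lemma \ref{l:shift} with $y=0$, $\rho=\rho_j/10$, $U=\Lambda_{\rho_{j+1}}(z)$ and $v=-z$.
As $v\in\Z^d$, the translated $\sigma_x$ have the same law.
So every $\beta_z$ is at most the conditional probability of $\{X\lr\Lambda_{t_{j+1}}\}$ when the inside of $\Lambda_n$ is sampled from $Q_{0,\rho_{j+1}}$.
Hence $E\beta\le g_{j+1}$.

The conditional probability of $\{X\lr\Lambda_{t_j}\}$ is at most $\min(1,N\beta)\le\beta+N\beta(1-\beta)$. Therefore
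\begin{equation}\label{e:halving}
g_j\le g_{j+1}+N\sum_zE\big[\beta_z(1-\beta_z)\big].
\end{equation}

\prg{Step 2: bounding the variances}
Fix $z$ and let $A=\{X\lr D_z\}$. Given $\mathcal F$, run the following algorithm on the tiles of $\Lambda_n$.
As long as there is an unrevealed tile $T_x$ for which the revealed variables guarantee $X\lr\Lambda_3(x)$, reveal the first such tile.

When the algorithm stops, no vacant path from $X$ hits the union of the boxes $\Lambda_3(x)$ with $T_x$ unrevealed.
Indeed, such a path stopped at its first hit would avoid all balls of unrevealed tiles, and the algorithm would go on.
So the algorithm determines $A$.
It reveals $T_x$ with conditional probability at most that of $\{X\lr\Lambda_3(x)\}$.
Let $G_{j,n}$ be the $\mathcal F$-measurable event that the latter exceeds $\eta$ for some $x\in\Z^d\cap\Lambda_{n-\eta\rho_j}$.

Fix a tile $T_x\subset\Lambda_n$.
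Let $q_0$ and $q_1$ be the probabilities of $A$ given the frame and all other tiles, and given $\sigma_x=0$ and $\sigma_x=1$ respectively.
Set $q=q_0+\alpha(q_1-q_0)$.
By Lemma \ref{l:thin}, $q_0(1-q_0)\le(q_1-q_0)/\delta$.
Thus resampling $T_x$ changes the outcome with conditional probability
$$2q(1-q)\le2q_0(1-q_0)+2(q_1-q_0)\le4(q_1-q_0)/\delta.$$
Let $d_x=E(q_1-q_0)$, which does not depend on $n$. By Russo's formula, $\sum_xd_x\le\partial_\alpha Q_{0,\rho_j}(A)$.
Apply the OSSS inequality given $\mathcal F$, on the complement of $G_{j,n}$. This yields
$$
E\big[\beta_z(1-\beta_z)\big]\le Q_{0,\rho_j}(G_{j,n})+\frac4\delta\Big(\eta\sum_xd_x+\sum_{x\in\Lambda_n\setminus\Lambda_{n-\eta\rho_j}}d_x\Big).
$$
A given $x$ appears in the last sum for a proportion at most $6\eta$ of the values of $n$.
The average of $\partial_\alpha Q_{0,\rho_j}(A)$ over $\alpha\in[0,\alpha_0]$ is at most $1/\alpha_0$.
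We now average \eqref{e:halving} over $n$ and $\alpha$, and sum over $j<m$.
The derivative terms contribute at most $28\cdot81^{2d}m\eta/(\delta\alpha_0)\le w/2$.
Hence, for some $\alpha$,
\begin{equation}\label{e:alternative}
g_m\ge\frac w4\qquad\hbox{or}\qquad Q_{0,\rho_j}(G_{j,n})\ge\frac{w}{4\cdot81^{2d}m}\ \hbox{ for some }j<m\hbox{ and some }n.
\end{equation}

\prg{Step 3: a tiny box is reached}
We claim that there is $y\in\Z^d$ with $\Lambda_{1/\eta}(y)\subset\Lambda_{bt}$ and
\begin{equation}\label{e:tiny}
Q_{y,1/\eta}\big(X\lr\Lambda_3(y)\big)\ge\eta^{2d+3}.
\end{equation}
In the first case of \eqref{e:alternative}, this follows from a union bound over $y\in\Z^d\cap\Lambda_{t_m}$, because $t_m\le\eta^{-2}$ and $\rho_m-t_m\ge1/\eta$.

In the second case, set $\rho=\eta\rho_j/10\ge1/\eta$ and $\ell=\max(1,\lfloor\delta\rho/(2\sqrt d)\rfloor)$.
Let $\mathcal N=\ell\Z^d\cap\Lambda_{n-\eta\rho_j}$. It has at most $(120\sqrt d/(\delta\eta))^d\le\eta^{-2d}$ points.
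On $G_{j,n}$, take $x$ as in the definition of this event and $y\in\mathcal N$ with $|y-x|\le\delta\rho/2$.
Given $\mathcal F$, the box $\Lambda_{3\rho}(x)$ is free.
Apply Lemma \ref{l:shift} around $x$, with $U=\Lambda_\rho(x)$ and $v=y-x$.
It shows that $\{X\lr\Lambda_3(y)\}$ has conditional probability more than $\eta$ when the inside of $\Lambda_n$ is sampled from $Q_{y,\rho}$. Therefore
$$\sum_{y\in\mathcal N}Q_{y,\rho}\big(X\lr\Lambda_3(y)\big)\ge\eta\,Q_{0,\rho_j}(G_{j,n})\ge\eta^3,$$
and \eqref{e:tiny} follows.

\prg{Step 4: finding an untouched place}
Work under $Q_{y,1/\eta}$. For $x\in\Z^d$, let $h(x)$ be the probability of $\{X\lr\Lambda_3(x)\}$.
Let $h^*(x)$ be the probability that, in addition, $\sigma$ vanishes on the $12^d$ tiles of $\Lambda_6(x)$.

Suppose $\Lambda_9(x)\subset\Lambda_{1/\eta}(y)$.
The event $\{X\lr\Lambda_9(x)\}$ is independent of those $12^d$ tiles.
The box $\Lambda_9(x)$ is covered by $3^d$ boxes $\Lambda_3(x')$ with $x'\in\Z^d\cap\Lambda_6(x)$.
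As $12^d3^d\alpha\le1/2$,
$$h(x)\le h^*(x)+\frac12\max_{x'\in\Z^d\cap\Lambda_6(x)}h(x').$$
Iterate this $k=\lfloor1/(12\eta)\rfloor$ times from $y$. We get $h(y)\le2\max h^*+2^{-k}$, the maximum being over the points used.
Since $2^{-k}\le\eta^{2d+3}/2$, \eqref{e:tiny} gives one of these points $x$ with $h^*(x)\ge\eta^{2d+3}/4$.
On the event defining $h^*(x)$, the sprinkling is at most the function $u$ of the statement. \finpreuve

We now iterate the lemma. Set $R(\delta)=10^6d/\delta^2$.

\begin{prop}\label{p:focus}
Let $\epsilon\in]0,1[$. There exists $C_2=C_2(d,\epsilon,M)$ such that the following holds for all $\delta$, $\nu\in\mathcal M$, $0<t'\le t$ and $z\in\Lambda_t$.
If $\Lambda_{R(\delta)t}$ is free, then
$$
P_\delta\big(X\lr\Lambda_{t'}(z)\big)\ge\exp(-\delta^{-C_2})\,(t'/t)^\epsilon\,P_0(X\lr\Lambda_t).
$$
\end{prop}

\prg{Proof}
Let $R=3b^2$ and $K=\delta^{-C_3}$, where $C_3=C_3(d,\epsilon)$ is large.
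Fix $t'$. Set $\gamma(t)=1$ for $t\le t'$ and $\gamma(t)=(t'/(KRt))^\epsilon$ for $t>t'$.
We prove that, for every $\nu$, every $t$ and every frame in which $\Lambda_{Rt}$ is free,
\begin{equation}\label{e:induction}
P_{3\delta}(X\lr\Lambda_{t'})\ge\gamma(t)\exp\Big(-(4RK)^d\int r^d\nu(dr)\Big)P_0(X\lr\Lambda_t).
\end{equation}
The proposition follows by using \eqref{e:induction} with $\delta/3$ and with the box $\Lambda_{2t}(z)\supset\Lambda_t$.
By averaging, \eqref{e:induction} extends to random frames.
It is obvious for $t\le t'$. Let $t>t'$, and assume it at all scales up to $t/20$.

Set $s=t/K$. With probability at least
$$\exp\Big(-(4RK)^d\int_{r>s}r^d\nu(dr)\Big),$$
no point of $\xi$ with $r>s$ has its ball $B(c,r)$ meeting $\Lambda_{Rt}$.
Conditioning on this event can only increase $P_0(X\lr\Lambda_t)$.
We then freeze the other balls with $r>s$, without sprinkling them, and $\Lambda_{Rt}$ remains free.
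So it suffices to prove \eqref{e:induction} when $\nu$ is carried by $]0,s]$.

Let $w=P_0(X\lr\Lambda_t)$, which we may assume positive.
We look for $t_1\in[s/R,t/20]$, a point $x'\in\Lambda_{4bt}$, and a sprinkling $u\le2\delta$ vanishing on $\Lambda_{2Rt_1}(x')$, such that
\begin{equation}\label{e:onestep}
P_u\big(X\lr\Lambda_{t_1}(x')\big)\ge(t_1/t)^\epsilon w.
\end{equation}
Let $H=\{X\lr\Lambda_{4bt}\}$ and $\Gamma=(100b)^d$.
If $P_0(H)\ge\Gamma w$, take $t_1=t/20$ and $u=0$, and cover $\Lambda_{4bt}$ by at most $\Gamma$ boxes $\Lambda_{t_1}(x')$.

Otherwise, freeze the balls centered outside $\Lambda_{3bt}$.
They determine $H$, and $\Lambda_{2bt}$ remains free.
Given $H$, the event $\{X\lr\Lambda_t\}$ has probability at least $1/\Gamma$.
Lemma \ref{l:round}, applied under this conditional law, gives $x$ and $u$ with
$$P_u\big(X\lr\Lambda_{3s}(x)\big)\ge P_0(H)\Big(\frac{\delta}{\Gamma\ln K}\Big)^{C_1}\ge w\Big(\frac{\delta}{\Gamma\ln K}\Big)^{C_1}.$$
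Take $t_1=s/R$ and cover $\Lambda_{3s}(x)$ by at most $(4R)^d$ boxes $\Lambda_{t_1}(x')$ centered in it.
For large $C_3$ we have $(4R)^d(\Gamma\ln K/\delta)^{C_1}\le K^\epsilon$. This gives \eqref{e:onestep} again.

Now apply Lemma \ref{l:shift} with $y=0$, $\rho=b^2t$, $U=\Lambda_{2Rt_1}(x')$ and $v=-x'$.
We get $P_{u'}(X\lr\Lambda_{t_1})\ge(t_1/t)^\epsilon w$, where $u'=0$ on $\Lambda_{2Rt_1}$ and $u'=3\delta$ elsewhere.
Freeze the balls centered outside $\Lambda_{2Rt_1}$, with sprinkling $3\delta$.
As $s\le Rt_1$, the box $\Lambda_{Rt_1}$ remains free, and we can use \eqref{e:induction} at scale $t_1$.
Since $\gamma(t_1)(t_1/t)^\epsilon\ge\gamma(t)$, this proves \eqref{e:induction} at scale $t$. \finpreuve

\subsection{Proof of Proposition \ref{p:key}}

Write $J(\Lambda)=\{X\lr\Lambda\}\cap\{Y\lr\Lambda\}$.

\begin{lemma}\label{l:cubic}
Given $\delta$ and $M$, there exist $R'\ge1$ and $c_1\in]0,1[$ such that, if $\nu\in\mathcal M$, $t\ge1$ and $\Lambda_{R't}$ is free, then
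$$P_\delta(X\lr Y)\ge c_1P_0\big(J(\Lambda_t)\big)^3.$$
\end{lemma}

\prg{Proof}
For $n\ge0$ set
$$\delta_n=\frac{\delta}{4(n+1)^2},\qquad\Delta_n=2\sum_{i\ge n}\delta_i\le\delta,\qquad R_n=R(\delta_n),\qquad\theta_n=\theta^{3^n}.$$
Let $C_2$ be given by Proposition \ref{p:focus} for $\epsilon=1/200$.
There exists $\theta_*\in]0,1/9]$ such that, for all $\theta\le\theta_*$ and all $n$,
$$\theta_n\le\min(\delta_n,1/R_{n+1})\qquad\hbox{and}\qquad\theta_n^{0.1}\le\min\big(\exp(-\delta_n^{-C_2}),\exp(-4^dM)\big).$$
For such $\theta$ we prove the following, for all $n$, $\nu\in\mathcal M$ and $t\ge1$:
\begin{equation}\label{e:claim}
\hbox{if $\Lambda_{R_nt}$ is free and $P_0(J(\Lambda_t))\ge\theta_n$, then }P_{\Delta_n}(X\lr Y)\ge\theta_{n+1}.
\end{equation}
The lemma follows on taking $n=0$ and $\theta=\min(\theta_*,P_0(J(\Lambda_t)))$.

Let $t'=\max(1,\theta_n^{20}t)$ and $z\in\Lambda_t$.
By Proposition \ref{p:focus}, each of $X$ and $Y$ is joined to $\Lambda_{t'}(z)$ with $P_{\delta_n}$-probability at least $\theta_n^{1.2}$.
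By the FKG inequality, for any increasing event $E$ with $P_{\delta_n}(E)\ge\exp(-4^dM)$,
\begin{equation}\label{e:both}
P_{\delta_n}\big(J(\Lambda_{t'}(z))\cap E\big)\ge\theta_n^{2.5}.
\end{equation}
If $t'=1$, take $z=0$ and let $E$ be the event that no ball meets $\Lambda_1$. This gives \eqref{e:claim}.

If $t'>1$, we deduce \eqref{e:claim} from the same statement for $(n+1,t')$. This suffices, as the scale reaches $1$ after finitely many steps.
Let $\rho=R_{n+1}t'$. Choose $m\ge\theta_n^{-18}$ points $z_i\in\Lambda_t$ such that the boxes $Z_i=\Lambda_{2\rho}(z_i)$ are disjoint.
Start from the balls with sprinkling $\delta_n$, and call a ball small if its radius is at most $\rho$.
Let $E_i$ be the event that only small balls meet $\Lambda_\rho(z_i)$, and let $G_i=J(\Lambda_{t'}(z_i))\cap E_i$.
By \eqref{e:both}, $P(G_i)\ge\theta_n^{2.5}$.

Let $A_i$ be the event $\{X\lr Y\}$ after the small balls centered in $Z_1\cup\dots\cup Z_i$ have received an extra sprinkling $\Delta_{n+1}+\delta_n$.
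The events $A_i$ increase with $i$, and $P(A_m)\le P_{\Delta_n}(X\lr Y)$.
Let $\mathcal H_i$ be generated by everything but the small balls centered in $Z_i$.

Suppose $P(G_i\,|\,\mathcal H_i)\ge\theta_{n+1}$. Then $E_i$ holds.
Freeze all other balls, as they are in $A_{i-1}$. The box $\Lambda_\rho(z_i)$ is then free.
By \eqref{e:claim} for $(n+1,t')$, the sprinkling $\Delta_{n+1}$ in $Z_i$ raises the conditional probability of $\{X\lr Y\}$ to at least $\theta_{n+2}=\theta_n^9$.
By Lemma \ref{l:thin}, the further sprinkling $\delta_n$ multiplies the probability of the complement by at most $1-\delta_n\theta_n^9$. So
$$P(A_i\setminus A_{i-1}\,|\,\mathcal H_i)\ge\delta_n\theta_n^9\,P(A_{i-1}^c\,|\,\mathcal H_i)\ge\delta_n\theta_n^9\,P(G_i\setminus A_m\,|\,\mathcal H_i).$$
The case $P(G_i\,|\,\mathcal H_i)<\theta_{n+1}$ contributes at most $\theta_{n+1}=\theta_n^3$ to $P(G_i)$. Hence
$$P(A_i)-P(A_{i-1})\ge\delta_n\theta_n^9\big(\theta_n^{2.5}-\theta_n^3-P(A_m)\big).$$
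Sum over $i$ and use $m\delta_n\theta_n^9\ge\theta_n^{-8}$. We get $P(A_m)\ge\theta_n^{2.5}-\theta_n^3-\theta_n^8\ge\theta_n^3$. \finpreuve

\prg{Proof of Proposition \ref{p:key}}
Let $k=\lceil2/\delta\rceil$, $t_j=(4R')^jt$ and $R=(4R')^k$.
Let $w=P_0(J(\Lambda_t))$. If $w=0$ there is nothing to prove, so assume $w>0$.
Set $w_j=P_\delta(J(\Lambda_{t_j}))$. By Lemma \ref{l:thin}, $w_0\ge w^{1-\delta}$.
The product of the ratios $w_j/w_{j+1}$, $j<k$, is at least $w_0$. Choose $j$ with $w_j/w_{j+1}\ge w_0^{1/k}$.

Freeze the balls centered outside $\Lambda_{2R't_j}$, with sprinkling $\delta$.
They determine $J(\Lambda_{t_{j+1}})$, and $\Lambda_{R't_j}$ remains free.
Apply Lemma \ref{l:cubic} to $\nu_\delta$ in this frame, and then Jensen's inequality given $J(\Lambda_{t_{j+1}})$:
$$
P_{2\delta}(X\lr Y)\ge c_1w_{j+1}\Big(\frac{w_j}{w_{j+1}}\Big)^3\ge c_1w_0^{1+2/k}\ge c_1w^{(1-\delta)(1+\delta)}\ge c_1w.
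$$
By Lemma \ref{l:thin} again,
$$1-P_{3\delta}(X\lr Y)\le(1-\delta c_1w)\big(1-P_0(X\lr Y)\big).$$
With the FKG inequality, this gives
$$P_{3\delta}(X\lr Y)-P_0(X\lr Y)\ge\delta c_1w\,P_0(X\not\lr Y)\ge\delta c_1P_0\big(J(\Lambda_t),\,X\not\lr Y\big).$$
If $X$ is joined to $Y$ in $V_0\cup\Lambda_t$ but not in $V_0$, then $J(\Lambda_t)$ occurs. So we can take $\kappa=\delta c_1$. \finpreuve

\section{Proof of Theorem \ref{th:main}}\label{s:proof}

The theorem rests on the following statement.

\begin{prop}\label{p:slab}
If $\limsup_{r\to\infty}p(r,\nu)>0$ then, for every $\delta$, the intersection of $V(\nu_{4\delta})$ with some slab percolates.
\end{prop}

We first show that distant boxes are joined with high probability.

\begin{lemma}\label{l:exist}
Assume $\limsup p(r,\nu)>0$. Let $\delta$, $\ell>2$ and $\eta\in]0,1[$ be given.
There are arbitrarily large $t$ such that, whenever $2t\le|x|\le\ell t$, the set $V\big((\nu_\delta)^{\le t/2}\big)$ joins $\Lambda_t$ to $\Lambda_t(x)$ inside $\overline B(0,\ell t)$ with probability at least $1-\eta$.
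\end{lemma}

\prg{Proof}
Take $r$ along a sequence on which $p(2r,\nu)$ is bounded below, and let $a=r/(2\sqrt dR(\delta))$.
Cover $S(r)$ by a bounded number of translates of $\Lambda_a$ centered on it.
This shows that $P(\Lambda_a\lr S(r)\hbox{ in }V(\nu))$ is bounded below.
Apply Proposition \ref{p:focus} with $Z=\R^d$, $F=\overline B(0,r)$ and $X=S(r)$.
For every $\epsilon>0$ there is $c_\epsilon>0$ such that, along the sequence,
\begin{equation}\label{e:onearm}
P\big(\Lambda_1\lr S(r)\hbox{ in }V(\nu_\delta)\big)\ge c_\epsilon r^{-\epsilon}.
\end{equation}

Let $t_j=(4\ell)^j$, and let $H_j$ be the event that the balls of radius at most $t_j/2$ leave a vacant path from $S(t_j)$ to $S(\ell t_j)$.
These events are independent.
The event in \eqref{e:onearm} implies $H_j$ whenever $\sqrt d\le t_j\le r/\ell$.
If $\limsup P(H_j)<1$, its probability would be at most a fixed negative power of $r$ for large $r$. This contradicts \eqref{e:onearm}, so $\limsup P(H_j)=1$.

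Let $t=t_j$ and $2t\le|x|\le\ell t$. The sphere $S(|x|)$ is covered by at most $n=n(d,\ell)$ balls of radius $t$ centered on it.
On $H_j$, one of them is joined to $\overline B(0,t)$ inside $\overline B(0,\ell t)$.
By rotation invariance and the FKG inequality, this fails for the ball centered at $x$ with probability at most $(1-P(H_j))^{1/n}$. \finpreuve

\prg{Proof of Proposition \ref{p:slab}}
Let $M=\int(1+r)^d\nu(dr)$, and let $R$ and $\kappa$ be given by Proposition \ref{p:key}.
We shall choose an integer $N\ge d$, then $\eta$, then $t\ge1$ given by Lemma \ref{l:exist} for $\ell=15RN$.
Set $L=5RtN$, so that $\ell t=3L$, and consider the slab $\mathbb S=\R^2\times[-3L,3L]^{d-2}$.
We view $\Z^2$ as a subset of $\R^d$.

Consider the Boolean model driven by $\nu_\delta$. Call a ball large if its radius exceeds $t/2$, and small otherwise.
The sites are the points of $5Rt\,\Z^2$.
A site $x$ is clear if no large ball meets $\Lambda_{Rt}(x)$.
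Toss at each site an independent coin, which succeeds with probability $\kappa$.
Let $V^+$ be the union of $V(\nu_\delta)$ and of the boxes $\Lambda_t(x)$, over the clear sites $x$ whose coin succeeds.

\prg{Step 1: $V^+$ percolates in the slab}
The cell $a\in\Z^2$ consists of the $N^2$ sites of $La+5Rt\{0,\dots,N-1\}^2$.
Let $U_a$ be the union of the balls $\overline B(x,3L)$ over these sites. The cell is good if:
\begin{enumerate}
\item[(i)] the coin of one of its sites succeeds;
\item[(ii)] for each of its sites $x$ and each site $x'$ of the four adjacent cells, the small balls leave a vacant path from $\Lambda_t(x)$ to $\Lambda_t(x')$ inside $\overline B(x,3L)$;
\item[(iii)] no large ball meets $U_a$.
\end{enumerate}
All sites of a good cell are clear. An infinite path of adjacent good cells therefore yields an unbounded path in $V^+\cap\mathbb S$.

Let $L_k=10^kL$. Let $W_k$ be the set of cells for which (i) or (ii) fails, or for which $U_a$ meets a large ball of radius at most $L_k$.
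The cells that are not good form the union of the $W_k$.
Whether $a\in W_k$ depends only on the coins and the balls centered within distance $6L_k$ of $La$.
With the notation of Lemma \ref{l:planar} in the appendix, and with $C=C(d)$,
$$
\epsilon_0\le(1-\kappa)^{N^2}+4N^4\eta+C\ell^d\int_{r>t/2}r^d\nu_\delta(dr),\qquad
\epsilon_k\le C\int_{]L_{k-1},L_k]}r^d\nu_\delta(dr)\quad(k\ge1).
$$
By \eqref{e:moment}, we can make $\sum_k\epsilon_k$ as small as we like by choosing $N$, $\eta$ and $t$ in this order.
By Lemma \ref{l:planar}, with probability at least $1/2$ an infinite path of good cells starts from the cell $0$.

Let $\mathbb S_n$ be the set of points of $\mathbb S$ with $\max(|x_1|,|x_2|)\le5Rt(n+1/2)$, and let $Y_n$ be its subset where equality holds.
We have shown that, for all $n>N$,
\begin{equation}\label{e:plus}
P\big(Y_N\lr Y_n\hbox{ in }V^+\cap\mathbb S_n\big)\ge1/2.
\end{equation}

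\prg{Step 2: trading the added boxes for sprinkling}
Condition on the large balls, and treat the clear sites of $\mathbb S_n$ one after the other.
At the site $x$, discard the coin and apply the sprinkling $3\delta$ to the small balls centered in $Z_x=\Lambda_{2Rt}(x)$.

This does not decrease the probability in \eqref{e:plus}.
Indeed, condition on everything but the coin of $x$ and the small balls centered in $Z_x$.
These balls do not meet the boxes added at other sites, so those boxes can be included in $F$.
We obtain a frame with $Z=Z_x$, $X=Y_N$ and $Y=Y_n$, in which $\Lambda_{Rt}(x)$ is free.
Proposition \ref{p:key} is exactly the inequality we need.

The sets $Z_x$ are disjoint, so at the end each ball has received an extra sprinkling of at most $3\delta$.
Thus $V(\nu_{4\delta})\cap\mathbb S$ joins $Y_N$ to $Y_n$ with probability at least $1/2$, for every $n$.
These events decrease with $n$, and only finitely many components meet $Y_N$.
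So there is an unbounded component with probability at least $1/2$, and almost surely by ergodicity. \finpreuve

\prg{Proof of Theorem \ref{th:main} and Corollary \ref{c:trunc}}
Let $\lambda<\widehat\lambda_c^*(\mu)$, so that $p(r,\lambda\mu)$ does not tend to $0$.
By Proposition \ref{p:slab} and \eqref{e:scaling}, $V(e^{-8d\delta}\lambda\mu)$ percolates in a slab for every $\delta$.
Hence $\lambda^*_{\rm slab}\ge\widehat\lambda_c^*$, and the three thresholds are equal. This also gives the second item.

If $\lambda>\lambda_c^*(\mu)$, we now know that $p(r,\lambda\mu)\to0$.
By Lemma \ref{l:sub}, there is $r_0$ such that connection probabilities decay exponentially in $V(\lambda\mu^{\le r_0})$.
This set contains $V(\lambda\mu)$, which gives the first item.
It also shows that $\lambda_c^*(\mu)\le\lambda_c^*(\mu^{\le r})\le\lambda$ for all $r\ge r_0$, which gives the corollary. \finpreuve

\appendix

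\section{Two renormalization lemmas}

Both lemmas are standard. The first follows the scheme of \cite{G08}, also used in \cite{ATT2,Penrose}.
In its statement and proof, distances are measured in the sup norm.

\begin{lemma}\label{l:planar}
Let $W_0\subset W_1\subset\cdots$ be stationary random subsets of $\Z^2$.
Assume that the restrictions of $W_k$ to two sets at distance more than $12\cdot10^k$ are independent.
Let $\epsilon_0=P(0\in W_0)$. For $k\ge1$, let $\epsilon_k$ be the probability that $W_k\setminus W_{k-1}$ meets $[-10^{k+2},10^{k+2}]^2$.
If $\sum_k\epsilon_k$ is below some absolute constant, then with probability at least $1/2$ an infinite nearest-neighbor path starts from $0$ and avoids $\bigcup_kW_k$.
\end{lemma}

\prg{Proof}
Let $n_k=10^{k+1}$. Let $E_k(a)$ be the event that a $*$-connected path in $W_k$ goes from distance at most $n_k$ to distance $2n_k$ from $a$, and let $q_k$ be its probability.
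Below, $C$ denotes absolute constants.

Suppose that $E_{k+1}(0)$ occurs. Outside an event of probability $\epsilon_{k+1}$, the path lies in $W_k$.
Then $E_k(a)$ and $E_k(a')$ occur for some $a,a'\in n_k\Z^2$ of norms $n_{k+1}$ and $2n_{k+1}$.
For given $a$ and $a'$ these two events are independent.
Thus $q_{k+1}\le Cq_k^2+\epsilon_{k+1}$, and $q_0\le C\epsilon_0$.
If $\sum\epsilon_k$ is small, induction gives $q_{k+1}\le q_k/2+\epsilon_{k+1}$ for all $k$, and so $\sum q_k\le C\sum\epsilon_k$.

If the required path does not exist, then $\bigcup W_k$ contains $0$ or a $*$-connected circuit around $0$.
Let $n$ be the largest norm on this circuit, with $n=0$ in the first case.
Discard the events defining $\epsilon_k$ for $k\ge1$.
If $n<30$, then $W_0$ meets $[-30,30]^2$.
Otherwise, let $k$ be such that $3n_k\le n<30n_k$.
The circuit lies in $W_k$ and has diameter at least $n$.
So $E_k(a)$ occurs for one of a bounded number of points $a\in n_k\Z^2$.
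The total probability is at most $C\sum(\epsilon_k+q_k)$. \finpreuve

\begin{lemma}\label{l:sub}
If $p(r,\nu)\to0$, there exist $r_0$ and $c>0$ such that, for all large $r$,
$$P\big(S(1)\lr S(r)\hbox{ in }V(\nu^{\le r_0})\big)\le e^{-cr}.$$
\end{lemma}

\prg{Proof}
Bounding the probability that a ball of radius more than $r_0$ meets $\overline B(0,r_0)$, we get
$$p(r_0,\nu^{\le r_0})\le p(r_0,\nu)+4^d\int_{r>r_0}r^d\nu(dr),$$
which tends to $0$ as $r_0\to\infty$.
Call $z\in(r_0/(2\sqrt d))\Z^d$ open if $V(\nu^{\le r_0})$ joins $z+S(r_0/2)$ to $z+S(r_0)$.
This site percolation has a range of dependence which, in lattice units, depends only on $d$.
For large $r_0$ its density is small. Counting paths then shows that the length of the longest self-avoiding $*$-connected open path from a given site has an exponential tail.
Finally, along a vacant path of diameter more than $2r_0$, the nearest lattice site is always open.
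A vacant path from $S(1)$ to $S(r)$ thus yields an open path, starting near the origin, whose length is at least a constant times $r/r_0$. \finpreuve

\end{document}
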